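# Retractions and sequential limits in the bidual of a Lipschitz-free space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lipschitz-free space $\mathcal F(X)$ over a Banach space $X$ is a uniform retract of its bidual if and only if $X$ is isomorphic to a Hilbert space, and we compute the best Lipschitz constant of a retraction. Thus $\mathcal F(c_0)$ and $\mathcal F(\ell_p)$, $1\le p<\infty$, $p\ne2$, are separable counterexamples to Lindenstrauss's retraction problem. The method also gives a counterexample inside $L_1$. We then prove that $\mathcal F(\ell_1)$ and the free spaces over all reflexive spaces are weakly sequentially complete, whereas $\mathcal F(L_1)$ contains $c_0$.

## 1. Introduction

All Banach spaces are real. For a pointed metric space $M$, the free space $\mathcal F(M)$ is the closed span of the evaluations $\delta(x)$ in $\mathrm{Lip}_0(M)^*=\mathcal F(M)^{**}$.

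Aliaga and Pernecká [2, 3] and Raad [20] gave criteria for a functional on $\mathrm{Lip}_0(M)$ to belong to $\mathcal F(M)$. We study two global questions behind such criteria. Can one assign to every functional a "weak\* continuous part" in a uniformly continuous way? Can a weak\* convergent sequence in $\mathcal F(M)$ have its limit outside $\mathcal F(M)$?

### Retractions

Lindenstrauss [15] asked in 1964 whether every Banach space is a Lipschitz, or uniform, retract of its bidual. Kalton [13] found a nonseparable counterexample. He also gave positive answers for spaces with an unconditional finite-dimensional decomposition and for separable order continuous lattices. A separable counterexample appeared in November 2026 [19, §8]. It is a $c_0$-sum of renormings of a specially constructed $\mathcal L_\infty$-space.

For free spaces, the *linear* problem has been studied extensively. Cúth, Kalenda and Kaplický [9] proved that $\mathcal F(X)$ is complemented in its bidual when $\dim X<\infty$. Cúth and Kalenda [8] recently proved that, for separable $X$, this happens exactly when $X$ is isomorphic to a Hilbert space. The absence of a projection does not exclude a retraction: $c_0$ is an uncomplemented Lipschitz retract of $\ell_\infty$. We solve the nonlinear problem for every $X$.

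**Theorem A.** *For a Banach space $X$ and $L\ge1$, the following are equivalent.*

1. *There is a linear projection of $\mathcal F(X)^{**}$ onto $\mathcal F(X)$ of norm at most $L$.*
2. *There are a retraction $R:\mathcal F(X)^{**}\to\mathcal F(X)$ and $C\geq 0$ such that*
$$\|Ra-Rb\|\le L\|a-b\|+C\quad\text{for all }a,b.\tag{1.1}$$
3. *Every finite-dimensional subspace of $X$ is the range of a projection of norm at most $L$.*

*In particular, $\mathcal F(X)$ is a uniform retract of its bidual if and only if $X$ is isomorphic to a Hilbert space.*

The last sentence follows because a uniformly continuous map on a Banach space satisfies (1.1) for some $L,C$, and because condition 3 for some $L$ characterizes Hilbert spaces up to isomorphism [16]. Our retractions are defined on the whole bidual; we make no claim about uniform retractions between unit balls.

The main new implication is 2⇒3. Its linear case 1⇒3 is due to Cúth and Kalenda [8]. The implication 3⇒1 was known for finite-dimensional $X$ [6] and for separable Hilbert spaces [8]. The nonseparable case was left open in [8].

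The main step in the proof also gives a counterexample far from $c_0$.

**Theorem B.** *There is a closed subspace of $L_1[0,1]$ that is not a uniform retract of its bidual.*

### Sequential limits

A Banach space is weak\* sequentially closed in its bidual exactly when it is weakly sequentially complete. This is known for $\mathcal F(\mathbb R^n)$, by Cúth, Doucha and Wojtaszczyk [7] using a theorem of Bourgain [5]. It is also known for free spaces over superreflexive spaces, by Kochanek and Pernecká [14] and the compact reduction of [1]. See [17] for recent work.

To our knowledge, the cases of $\ell_1$ and of general reflexive spaces were open, as was the question whether $\mathcal F(\ell_1)$ contains $c_0$.

**Theorem C.**

(a) *If $X=(\sum_i X_i)_{\ell_1}$, where $(X_i)$ is a sequence of reflexive spaces, then $\mathcal F(X)$ is weakly sequentially complete. This includes $X=\ell_1$ and every reflexive $X$.*

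(b) *$\mathcal F(L_1[0,1])$ contains an isomorphic copy of $c_0$.*

Thus weak sequential completeness does not pass from $X$ to $\mathcal F(X)$, and neither $\mathcal F(c_0)$ nor $\mathcal F(L_1)$ embeds linearly into $\mathcal F(\ell_1)$.

Section 8 answers the problem that closes [20], using an example of Pelant.

## 2. Preliminaries

We fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For a Lipschitz function $f$, the pairing $\langle f,\mu\rangle$ means $\langle f-f(0),\mu\rangle$. On bounded subsets of $\mathrm{Lip}_0(M)$, the weak\* topology is that of pointwise convergence.

If $\nu$ is a finite signed Borel measure concentrated on a bounded separable set, then $f\mapsto\int f\,d\nu$ belongs to $\mathcal F(M)$. Indeed, it is the Bochner integral $\int\delta\,d\nu$.

We use the following two theorems.

**Linearization** (Lindenstrauss [15]; see [4, Theorem 7.2]). Let $Y$ be a dual Banach space. If $\rho:X\to Y$ is $L$-Lipschitz and is linear on a closed subspace $E\subset X$, then $\rho|_E$ extends to a linear operator $X\to Y$ of norm at most $L$.

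**Compact reduction** [1]. If $M$ is complete and $\mathcal F(K)$ is weakly sequentially complete for every compact $K\subset M$, then so is $\mathcal F(M)$.

For a 1-norming subspace $W\subset X^*$, let $\mathcal A_W$ be the algebra of functions $\varphi(\xi_1,\dots,\xi_n)$, where $\xi_i\in W$ and $\varphi\in C^1(\mathbb R^n)$ is bounded with bounded derivative. The next lemma is standard; compare [8].

**Lemma 1.** *Every 1-Lipschitz function on $X$ can be approximated, uniformly on any compact set, by 1-Lipschitz members of $\mathcal A_W$. In particular, $\mathcal A_W$ is 1-norming for $\mathcal F(X)$.*

*Proof.* It suffices to consider a finite set $F$ and a function with $\mathrm{Lip}f<1$. Choose $\xi_1,\dots,\xi_n\in B_W$ with $|f(x)-f(y)|\le\max_i|\xi_i(x-y)|$ on $F$. Then $f|_F$ factors through a 1-Lipschitz function on a subset of $\ell_\infty^n$. Extend that function by McShane's theorem, truncate, and mollify. ∎

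## 3. Lipschitz maps from $L_1$ into $\ell_1$

Let $E$ be a normed space with basis $e_1,\dots,e_d$ and coordinates $x_1,\dots,x_d$. Give the cube $Q=\{x:0\le x_l\le1\text{ for all }l\}$ its Lebesgue probability measure.

The following proposition is the heart of the paper. Conditions (a) and (b) say that $g$ is concentrated at arbitrarily fine scales. Condition (c) says that its image in $\ell_1$ nevertheless has little mass beyond a fixed index.

**Proposition 2.** *Let $\Phi_s:L_1(Q)\to\ell_1$, $s\in\mathbb N$, satisfy*
$$\|\Phi_s(g)-\Phi_s(g')\|\le\Lambda\|g-g'\|_1+c_s,\qquad c_s\to0.$$
*For each $\varepsilon\in(0,1)$ there are $s>1/\varepsilon$ and $J\in\mathbb N$ with the following property. For every $\eta>0$ there are $g\ge0$ in $L_1(Q)$ and a Lipschitz map $u:E\to E$ with $u(0)=0$ such that*

(a) $\left|\int_Q g-1\right|<\varepsilon$ *and* $\int_Q g\,\|Du-I_E\|<\varepsilon$;

(b) $\mathrm{Lip}\,u\le1+\varepsilon$ *and* $\sup_E\|u\|\le\eta$;

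(c) $\sum_{j\ge J}|\Phi_s(g)_j|<\varepsilon$.

The function $g$ will be a Riesz product. Let $\mathbb T=\mathbb R/\mathbb Z$. For $0<\beta\le\frac12$ and $t\in[0,1]^k$, define a probability density on $\mathbb T^k$ by
$$G_t(\theta)=\prod_{i=1}^k(1+\beta t_i\cos2\pi\theta_i).$$
The first lemma gives a bound independent of $k$.

**Lemma 3.** *Let $\tau:L_1(\mathbb T^k)\to\ell_1^k$ be $\Lambda$-Lipschitz. Suppose that $\tau_i(G_t)=0$ whenever $t_i=0$. Then*
$$\int_{[0,1]^k}\|\tau(G_t)\|\,dt\le2\beta\Lambda.$$

*Proof.* Fix $\gamma>0$. Replace the cosine by a step function with values in $[-1,1]$, so close to it that the resulting products $\tilde G_t$ satisfy $\|\tilde G_t-G_t\|_1\le\gamma$ for all $t$. They all lie in the space $Y$ of functions measurable with respect to one finite partition of $\mathbb T^k$.

Mollify $\tau|_Y$ to obtain a smooth $\Lambda$-Lipschitz map $\tilde\tau:Y\to\ell_1^k$ within $\gamma$ of $\tau$. Put $F(t)=\tilde\tau(\tilde G_t)$, so that $\|F(t)-\tau(G_t)\|\le(\Lambda+1)\gamma$.

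The derivative of $\tilde\tau$ at $\tilde G_t$ has the form $h\mapsto(\int a_ih)_{i\le k}$ with $a_i\in Y$. Testing it on indicators of atoms shows that $\sum_i|a_i|\le\Lambda$ almost everywhere. Since $|\partial_{t_i}\tilde G_t|\le2\beta\tilde G_t$, we get
$$\sum_i|\partial_{t_i}F_i(t)|\le2\beta\int\sum_i|a_i|\,\tilde G_t\le2\beta\Lambda(1+\gamma).$$
On the face $t_i=0$ we have $|F_i|\le(\Lambda+1)\gamma$. Hence $\int|F_i|\,dt\le(\Lambda+1)\gamma+\int|\partial_{t_i}F_i|\,dt$. Sum over $i$ and let $\gamma\to0$. ∎

Let $P_l$ be the projection $x\mapsto x_le_l$. Let $l(i)\in\{1,\dots,d\}$ be congruent to $i$ modulo $d$.

**Lemma 4.** *Given $\beta$ and $\varepsilon$, there are $k$ and Lipschitz functions $b_1,\dots,b_k$ on $\mathbb T^k$, with $b_i$ depending only on $\theta_1,\dots,\theta_{i-1}$, such that the operator*
$$M(\theta)=\sum_{i=1}^k b_i(\theta)\cos(2\pi\theta_i)P_{l(i)}$$
*satisfies*
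$$\max_\theta\|M(\theta)\|<1+\varepsilon,\qquad\iint\|M-I_E\|\,G_t\,d\theta\,dt<\varepsilon/2.$$

*Proof.* Let $k=dN$ and $\kappa=4/(\beta N)$, with $N$ large. Choose a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1+\varepsilon/3]$ and to $0$ on $[1+2\varepsilon/3,\infty)$. Define
$$M_0=0,\qquad b_i=\kappa\chi(\|M_{i-1}\|),\qquad M_i=M_{i-1}+b_i\cos(2\pi\theta_i)P_{l(i)},$$
so that $M=M_k$. By induction, $\|M_i\|\le1+2\varepsilon/3+\kappa\max_l\|P_l\|$. This is less than $1+\varepsilon$ for large $N$.

Under the probability density $\int G_t\,dt=\prod_i(1+\frac\beta2\cos2\pi\theta_i)$, the cosines are independent with mean $\beta/4$. Put
$$S_i=\kappa\sum_{j\le i}\cos(2\pi\theta_j)P_{l(j)}.$$
Its mean is $(i/k)I_E+O(1/N)$, uniformly in $i$. Each of its $d$ diagonal entries has variance at most $N\kappa^2=16/(\beta^2N)$. By Kolmogorov's maximal inequality,
$$\max_{i\le k}\|S_i-(i/k)I_E\|\to0\quad\text{in probability as }N\to\infty.$$
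When this maximum is at most $\varepsilon/3$, we have $M_i=S_i$ for all $i$. Thus $M\to I_E$ in probability. Since $M$ is uniformly bounded, it also converges in mean. ∎

*Proof of Proposition 2.* Choose $\beta$ with $2\beta\Lambda<\varepsilon/2$, and then $k$, $b_i$, $M$ by Lemma 4. For $\mathbf n\in\mathbb N^k$, write
$$\operatorname{Lim}=\lim_{n_1\to\mathcal U}\cdots\lim_{n_k\to\mathcal U}.$$
This is the limit along an ultrafilter on $\mathbb N^k$. For a function $h$ on $\mathbb T^k$, put $h^{\mathbf n}(x)=h(n_1x_{l(1)},\dots,n_kx_{l(k)})$. Then
$$\operatorname{Lim}\int_Qh^{\mathbf n}=\int_{\mathbb T^k}h\qquad(h\in C(\mathbb T^k)),\tag{3.1}$$
as one checks on characters.

*Step 1: the mass escaping with each frequency.* Let $a:\mathbb N^k\to\ell_1$ be bounded. Put $a^{(k)}=a$ and $a^{(i-1)}=\lim_{n_i\to\mathcal U}a^{(i)}$, with limits taken coordinatewise. Thus $a^{(0)}$ is a single vector of $\ell_1$. Define
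$$\sigma_i(a)=\operatorname{Lim}\|a^{(i)}-a^{(i-1)}\|.$$
Each $\sigma_i$ is a seminorm, and $\sigma_i(a)=0$ if $a$ does not depend on $n_i$.

If a bounded sequence $(y_n)$ in $\ell_1$ tends coordinatewise to $y$ along $\mathcal U$, then $\lim_{\mathcal U}\|y_n\|=\|y\|+\lim_{\mathcal U}\|y_n-y\|$. Applying this $k$ times gives
$$\operatorname{Lim}\|a-a^{(0)}\|=\sum_i\sigma_i(a)\le\operatorname{Lim}\|a\|.\tag{3.2}$$

For $h\in C(\mathbb T^k)$, let $\tau_i^s(h)=\sigma_i\big(\mathbf n\mapsto\Phi_s(h^{\mathbf n})\big)$. Then $\tau^s(0)=0$, and (3.1) and (3.2) give
$$\|\tau^s(h)-\tau^s(h')\|_{\ell_1^k}\le\Lambda\|h-h'\|_1+c_s.$$
So $\tau=\lim_{s\to\mathcal U}\tau^s$ extends to a $\Lambda$-Lipschitz map on $L_1(\mathbb T^k)$. If $t_i=0$, then $G_t^{\mathbf n}$ does not depend on $n_i$, and so $\tau_i(G_t)=0$.

*Step 2: choice of $t$, $s$ and $J$.* By Lemmas 3 and 4, there is $t$ with
$$\|\tau(G_t)\|+\int\|M-I_E\|\,G_t<\varepsilon.\tag{3.3}$$
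Choose $s>1/\varepsilon$ with $\|\tau^s(G_t)\|<\varepsilon$, and apply (3.2) to $a(\mathbf n)=\Phi_s(G_t^{\mathbf n})$. The tails of the single vector $a^{(0)}$ tend to zero, so there is $J$ with
$$\operatorname{Lim}\sum_{j\ge J}|\Phi_s(G_t^{\mathbf n})_j|<\varepsilon.\tag{3.4}$$

*Step 3: choice of $g$ and $u$.* As in convex integration, put
$$u_{\mathbf n}(x)=\sum_{i=1}^k b_i^{\mathbf n}(x)\,\frac{\sin(2\pi n_ix_{l(i)})}{2\pi n_i}\,e_{l(i)}.$$
Then $u_{\mathbf n}(0)=0$. With constants independent of $\mathbf n$,
$$\sup\|u_{\mathbf n}\|=O\Big(\sum_i\frac1{n_i}\Big),\qquad \operatorname*{ess\,sup}\|Du_{\mathbf n}-M^{\mathbf n}\|=O\Big(\sum_{j<i}\frac{n_j}{n_i}\Big).$$
Both right-hand sides tend to zero under $\operatorname{Lim}$. Given $\eta$, it follows from Lemma 4, (3.1), (3.3) and (3.4) that $g=G_t^{\mathbf n}$ and $u=u_{\mathbf n}$ satisfy (a)–(c) for all $\mathbf n$ in a member of the ultrafilter. ∎

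## 4. Theorem A: from a retraction to projections

The implication 1⇒2 is trivial. Assume 2, and let $E\ne\{0\}$ be a finite-dimensional subspace of $X$, with a cube $Q$ as in Section 3. We will construct an $L$-Lipschitz retraction $X\to E$. Linearization then gives condition 3.

### Derivatives at points of $E$

For $g\in L_1(Q)$ and $v\in X$, define $T(g,v)\in\mathcal F(X)^{**}$ by
$$\langle f,T(g,v)\rangle=\lim_{m\to\mathcal U}\int_Qg(x)\,m\big(f(x+v/m)-f(x)\big)\,dx.$$
This is linear in $g$, vanishes for $v=0$, and satisfies
$$\|T(g,v)-T(g,w)\|\le\|g\|_1\|v-w\|.\tag{4.1}$$

If $v\in E$, Rademacher's theorem gives $\langle f,T(g,v)\rangle=\int_Qg\,\partial_vf$. If moreover $g$ is smooth and supported in the interior of $Q$, this equals $-\int_Qf\,\partial_vg$, which defines an element of $\mathcal F(X)$. By density,
$$T(g,v)\in\mathcal F(X)\qquad(g\in L_1(Q),\ v\in E).\tag{4.2}$$

### Mass near $E$

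We use a form of Kalton's annular decomposition [11]. For $j\ge1$ and $\mu\in\mathcal F(X)$, let
$$A_j=\{x:2^{-j-1}<d(x,E)<2^{-j+1}\},$$
$$p_j(\mu)=\sup\{\langle f,\mu\rangle:\mathrm{Lip}f\le1,\ f=0\text{ off }A_j\}.$$

**Lemma 5.** *The seminorms $p_j$ satisfy $\sum_jp_j(\mu)\le4\|\mu\|$. If a Lipschitz function $f$ vanishes on $E$ and on $\{d(\cdot,E)\ge2^{-J}\}$, then*
$$|\langle f,\mu\rangle|\le5\,\mathrm{Lip}(f)\sum_{j\ge J}p_j(\mu).$$

*Proof.* Each point lies in at most two of the sets $A_j$. So a finite sum of 1-Lipschitz functions vanishing off distinct $A_j$ is 4-Lipschitz. This proves the first assertion.

Let $\omega_j$ be the tent function with support $[2^{-j-1},2^{-j+1}]$ and peak $\omega_j(2^{-j})=1$. Then $\mathrm{Lip}\,\omega_j=2^{j+1}$, while $|f|\le2^{-j+1}\mathrm{Lip}f$ on $A_j$. Hence $f_j=f\cdot\omega_j(d(\cdot,E))$ has Lipschitz constant at most $5\,\mathrm{Lip}f$. The partial sums of $\sum_{j\ge J}f_j$ are bounded in $\mathrm{Lip}_0(X)$ and converge pointwise to $f$. Thus $\langle f,\mu\rangle=\sum_{j\ge J}\langle f_j,\mu\rangle$, and the second assertion follows. ∎

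### The retraction onto $E$

Fix any bounded linear projection $P:X\to E$. Its norm will appear only in error terms. Fix also a finite set $V\subset X$ containing $0$, and $\varepsilon\in(0,1)$.

The retractions $R_s(a)=R(sa)/s$ satisfy (1.1) with $C/s$ in place of $C$. By Lemma 5, Proposition 2 applies to
$$\Phi_s(g)=\Big(\sum_{v\in V}p_j\big(R_sT(g,v)\big)\Big)_{j\ge1}.$$
Take $s$ and $J$ from the proposition, and then $g$ and $u$ for $\eta=2^{-J}$. Put $\mu_v=R_sT(g,v)$. For $v,w\in V$,
$$\|\mu_v-\mu_w\|\le L(1+\varepsilon)\|v-w\|+C\varepsilon,\qquad\sum_{j\ge J}p_j(\mu_v)<\varepsilon.\tag{4.3}$$

Extend $u$ to a map $U:X\to E$ by
$$U(x)=\big(1-2^Jd(x,E)\big)_+\,u(Px).$$
By (b), $\mathrm{Lip}\,U\le2\|P\|+1$. Let $\widehat U:\mathcal F(X)\to E$ be the operator with $\widehat U\delta(x)=U(x)$, and define $\rho(v)=\widehat U\mu_v$.

If $v\in V\cap E$, then $\mu_v=T(g,v)$ by (4.2). So $\rho(v)=\int_Qg\,Du\,v$, and (a) gives
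$$\|\rho(v)-v\|\le2\varepsilon\|v\|.\tag{4.4}$$

Now let $\xi\in B_{E^*}$. By (b), the function equal to $\xi\circ u$ on $E$ and to $0$ on $\{d(\cdot,E)\ge2^{-J}\}$ is $(1+\varepsilon)$-Lipschitz. Extend it to a $(1+\varepsilon)$-Lipschitz function $f$ on $X$. Lemma 5 applies to $f-\xi\circ U$, and with (4.3) it gives
$$|\langle f,\mu_v\rangle-\xi(\rho(v))|\le5(2\|P\|+3)\varepsilon\qquad(v\in V).$$
Taking the supremum over $\xi$, we obtain, for $v,w\in V$,
$$\|\rho(v)-\rho(w)\|\le L(1+\varepsilon)^2\|v-w\|+(2C+20\|P\|+30)\varepsilon.\tag{4.5}$$

Finally, let $V$ increase to $X$ and $\varepsilon\to0$ along an ultrafilter. The maps $\rho$ vanish at $0$ and are pointwise bounded in the finite-dimensional space $E$, so they have a pointwise limit. By (4.4) and (4.5), this limit is an $L$-Lipschitz retraction of $X$ onto $E$. This proves 2⇒3. ∎

## 5. Proof of Theorem B

Let $q:\ell_1\to\ell_2$ be a surjective operator of norm one. Let $\mathbb E_j$ be the conditional expectation onto the dyadic intervals of length $2^{-j}$ in $[0,1]$, and put $H_j=\mathbb E_jL_1(\ell_2)$. Define
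$$Z=\Big\{(x,(y_j))\in L_1(\ell_1)\oplus_1\Big(\sum_jH_j\Big)_{\ell_1}:\ q\circ x=\sum_jy_j\Big\}.$$
Since $\ell_2$ embeds isometrically into $L_1[0,1]$, so does $Z$.

Suppose that a retraction $R:Z^{**}\to Z$ satisfies (1.1), and define $R_s$ as before. For $x\in L_1(\ell_1)$, let $T_jx\in Z$ have first component $\mathbb E_jx$, have $y_j=q\circ\mathbb E_jx$, and have all other components zero. The weak\* limit $T=\lim_{\mathcal U}T_j$ is an operator $L_1(\ell_1)\to Z^{**}$ of norm at most $2$. If $q\circ x=0$, then $Tx=(x,0)\in Z$.

Fix a finite set $V\subset\ell_1$ containing $0$, and $\varepsilon\in(0,1)$. For $g\in L_1[0,1]$, write $R_sT(gv)=(x^v,(y_j^v))$. Apply Proposition 2 with $E=\mathbb R$ to
$$\Phi_s(g)=\Big(\sum_{v\in V}\|y_j^v\|\Big)_j,$$
taking $\eta=2^{-J-1}\varepsilon$. This choice ensures that $\|\mathbb E_Ju'\|_\infty\le\varepsilon$. Put $\rho(v)=\int_0^1u'x^v\in\ell_1$. Then
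$$\|\rho(v)-\rho(w)\|\le2L(1+\varepsilon)^2\|v-w\|+2C\varepsilon,$$
and $\|\rho(v)-v\|\le2\varepsilon\|v\|$ for $v\in V\cap\ker q$. Moreover, by (c),
$$\|q\rho(v)\|\le\sum_{j<J}\Big\|\int(\mathbb E_Ju')\,y_j^v\Big\|+2\sum_{j\ge J}\|y_j^v\|\le\varepsilon(4L\|v\|+C+2).$$

Take a pointwise weak\* limit in $\ell_1^{**}$ as $V$ increases and $\varepsilon\to0$. We obtain a Lipschitz map $\ell_1\to\ker q^{**}$ that is the identity on $\ker q$. Since $\ker q^{**}$ is a dual space, linearization gives an operator $A:\ell_1\to\ker q^{**}$ with the same property.

Then $I-A=Sq$ for an operator $S:\ell_2\to\ell_1^{**}$, and $q^{**}S=I_{\ell_2}$. So $\ell_2$ is isomorphic to a complemented subspace of the $L_1$-space $\ell_1^{**}$. This contradicts the Dunford–Pettis property of $L_1$-spaces. ∎

## 6. Theorem A: construction of the projection

We prove 3⇒1, following the vector measure strategy of [9, 6, 8]. By [16], $X$ has an equivalent Hilbert norm $|\cdot|$, which we use only for approximation and cutoffs. In Steps 1 and 2, $P$ runs through the directed set of finite-rank orthogonal projections.

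Let $K$ be the Stone–Čech compactification of $(X,\text{weak})$. Then $X$ is a $\sigma$-compact subset of $K$. By Singer's representation theorem, $\mathcal M=C(K;X^*)^*$ is the space of regular $X$-valued Borel measures of finite variation. By reflexivity, each $V\in\mathcal M$ has a Bochner density with respect to its variation $|V|$, which is computed in the original norm.

Put $\mathcal A=\mathcal A_{X^*}$. For $f\in\mathcal A$, the derivative $df$ extends to an element of $C(K;X^*)$ of norm $\mathrm{Lip}f$. Define
$$\partial V(f)=\int df\,dV\qquad(f\in\mathcal A).$$
By Lemma 1, we may regard $\mathcal F(X)$ isometrically as a space of functionals on $\mathcal A$. Let
$$\mathcal N=\{V\in\mathcal M:V\text{ is concentrated on }X,\ \partial V\in\mathcal F(X)\}.$$
This subspace is closed, and $\partial:\mathcal N\to\mathcal F(X)$ has norm at most one.

**Step 1.** *If $\partial V=\mu\in\mathcal F(X)$, then $\partial(V|_X)=\mu$.*

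Choose a smooth nonincreasing function $\chi$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. The function $g_{P,r}(x)=\chi(|Px|^2/r^2)$ lies in $\mathcal A$ and has Lipschitz constant $O(1/r)$, uniformly in $P$. For fixed $f\in\mathcal A$, the product rule gives
$$\int g_{P,r}\,df\,dV=\langle g_{P,r}f,\mu\rangle+O(1/r).$$

As $P$ increases, the extensions of $g_{P,r}$ to $K$ decrease. On $X$ their limit is $\chi(|x|^2/r^2)$. Off $X$ their limit is zero. Indeed, suppose that it is positive at $z\in K$, and let $x_\alpha\to z$ with $x_\alpha\in X$. For each $P$, eventually $|Px_\alpha|<r$. Hence the inner products $(x_\alpha,y)$ converge to a bounded linear functional of $y$. So $(x_\alpha)$ converges weakly in $X$, and $z\in X$.

By regularity of $V$, we may pass to the limit in $P$. Then let $r\to\infty$.

**Step 2.** *If $V\in\mathcal N$ and $a\in L_1(|V|)$, then $aV\in\mathcal N$.*

Write $V=v|V|$ and $\mu=\partial V$. By regularity,
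$$\sup_P\int\arctan|Px|\,d|V|=\int\arctan|x|\,d|V|.$$
Approaching this supremum along a sequence shows that $V$ is concentrated on a separable closed subspace $X_0$. Enlarge $X_0$ so that $v$ takes values in $X_0$ and $\mu\in\mathcal F(X_0)$. Choose finite-rank orthogonal projections $P_n$ increasing to the projection onto $X_0$.

If $f$ is bounded, Lipschitz and $C^1$, then $f\circ P_n\in\mathcal A$. Dominated convergence therefore gives $\int df\,dV=\langle f,\mu\rangle$ for all such $f$.

Let $a$ be a Lipschitz $C^1$ function with bounded support. For $f\in\mathcal A$ with $f(0)=0$, we obtain
$$\partial(aV)(f)=\langle af,\mu\rangle-\int f\,da(v)\,d|V|.$$
Both terms on the right define weak\* continuous functionals of $f\in\mathrm{Lip}_0(X)$. Hence $aV\in\mathcal N$. Such functions $a$ are dense in $L_1(|V|)$, and $\mathcal N$ is closed.

**Step 3.** *There is a linear projection $\Pi$ of $\mathcal M$ onto $\mathcal N$ with $\|\Pi\|\le L$.*

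Fix a finite set $F=\{V_1,\dots,V_n\}\subset\mathcal N$ and $\varepsilon\in(0,1)$. Put $m=\sum_i|V_i|$, and write $V_i=v_im$ with separably valued densities. Let $E(x)=\operatorname{span}\{v_i(x):i\le n\}$.

For any independent tuple $(e_i)_{i\in S}$ in $X$, condition 3 provides a projection $B=\sum_{i\in S}\xi_i\otimes e_i$ onto its span with $\|B\|\le L$. If $(w_i)_{i\in S}$ is close enough to $(e_i)_{i\in S}$, then $A=I+\sum_{i\in S}\xi_i\otimes(w_i-e_i)$ is invertible. The operator $ABA^{-1}$ then projects onto $\operatorname{span}(w_i)$, has norm at most $L+\varepsilon$, and depends continuously on $(w_i)$.

Partition $K$ according to the first subfamily of the $v_i(x)$ that is a basis of $E(x)$. By separability, countably many neighbourhoods of the above kind cover all the tuples that occur. We thus obtain a measurable field of projections $B_x$ onto $E(x)$, each of norm at most $L+\varepsilon$.

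For $V\in\mathcal M$, let $wm$ be its absolutely continuous part with respect to $m$, and put
$$\Pi_{F,\varepsilon}V=(B_xw(x))\,m.$$
On each piece of the countable partition, this measure has the form $\sum_i a_iV_i$ with $a_i\in L_1(m)$. So it belongs to $\mathcal N$ by Step 2. The linear map $\Pi_{F,\varepsilon}$ fixes $F$, and $|\Pi_{F,\varepsilon}V|\le(L+\varepsilon)|V|$.

For fixed $V$, these measures lie in the image of a ball of the reflexive space $L_2(|V|;X)$, hence in a weakly compact set. Their weak limit along an ultrafilter, as $F$ increases and $\varepsilon\to0$, defines $\Pi V$.

**Conclusion.** Given $\phi\in\mathcal F(X)^{**}$, the Hahn–Banach theorem gives $V\in\mathcal M$ with $\partial V=\phi|_{\mathcal A}$ and $\|V\|\le\|\phi\|$. Send $\phi$ to $\partial\Pi(V|_X)$.

If $\partial V=0$, then Step 1 gives $V|_X\in\mathcal N$ and $\partial\Pi(V|_X)=0$. So the map is well defined and linear. It has norm at most $L$, and by Step 1 it fixes $\mathcal F(X)$. This completes the proof of Theorem A. ∎

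## 7. Proof of Theorem C

### Part (a)

Let $W$ be the space of finitely supported elements of $X^*=(\sum_iX_i^*)_{\ell_\infty}$. Let $P_N$ now denote the projection of $X$ onto its first $N$ summands, with $P_0=0$.

By compact reduction, and since closed convex hulls of compact sets are compact, it suffices to treat $\mathcal F(K)$ for a compact convex set $K\ni0$.

Let $(\mu_n)$ be weakly Cauchy in $\mathcal F(K)$, and suppose that its weak\* limit $\phi$ is not in $\mathcal F(K)$. We may assume that each $\mu_n$ is finitely supported and has norm less than one. Write $\mu_n=\sum_i c_i(\delta(y_i)-\delta(x_i))$ with $\sum_i|c_i|\|y_i-x_i\|\le1$. Integrating along the segments $[x_i,y_i]$ gives a positive measure $\lambda_n$ on $K$ of mass at most one, and a Borel map $v_n:K\to B_X$, such that
$$\langle z,\mu_n\rangle=\int dz(v_n)\,d\lambda_n\qquad(z\in\mathcal A_W).\tag{7.1}$$
After passing to a subsequence, $\lambda_n\to\lambda$ weak\* in $C(K)^*$.

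**Claim.** *There is $\theta>0$ with the following property. For all $N$, $n_0$ and $\eta>0$, there are $n\ge n_0$ and a 2-Lipschitz $z\in\mathcal A_W$ such that*
$$\sup_K|z|<\eta,\qquad\int\|P_N^*dz\|\,d\lambda<\eta,\qquad\langle z,\mu_n\rangle>\theta.$$

By the Banach–Dieudonné theorem, $\phi$ is discontinuous on the unit ball of $\mathrm{Lip}_0(K)$ for uniform convergence. By Lemma 1, there are therefore $\theta>0$ and 1-Lipschitz functions $f_k\in\mathcal A_W$, converging uniformly on $K$ to some $f$, with $\phi(f-f_k)>\theta$ for all $k$. Indeed, a function on a metric space is continuous if it preserves the limits of all convergent sequences taken from a fixed dense subset.

For each $N$, the sequence $(P_N^*df_k)_k$ is bounded in the reflexive space $L_2(\lambda;P_N^*X^*)$. By diagonalization and Mazur's theorem, we may replace $(f_k)$ by successive convex combinations so that $(P_N^*df_k)_k$ is norm Cauchy for every $N$. The earlier properties of $(f_k)$ are preserved.

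Choose $k$ large, and then $n\ge n_0$ with $\langle f-f_k,\mu_n\rangle>\theta$. Finally choose $k'>k$ with $\langle f_{k'}-f_k,\mu_n\rangle>\theta$. Then $z=f_{k'}-f_k$ proves the claim.

We now glue these functions by Bourgain's product construction [5]. The point is that only the first coordinates of each derivative need to be damped. The remaining coordinates will form disjoint blocks in an $\ell_\infty$-sum.

Put $N_0=0$. We choose increasing integers $n_j,N_j$ and functions $z_j,h_j\in\mathcal A_W$, with $\mathrm{Lip}\,z_j\le2$. Writing $w_j=\prod_{i<j}(1-h_i)$, we require:

1. $z_j=z_j\circ P_{N_j}$ and $\langle z_j,\mu_{n_j}\rangle>\theta$;
2. $|z_j|\,\|dw_j\|\le2^{-j}\theta/4$ on $K$;
3. $\frac13\|P_{N_{j-1}}^*dz_j\|\le h_j\le1$ on $K$, and $\int h_j\,d\lambda<2^{-j}\theta/8$;
4. $\int(1-w_j)\,d\lambda_{n_j}<\theta/8$.

At stage $j$ we have $1-w_j\le\sum_{i<j}h_i$ on $K$, so requirement 4 holds for all large $n_j$. Apply the claim with $N=N_{j-1}$ and small $\eta$ to choose $z_j$ and $n_j$. Then choose $N_j$ large enough, and obtain $h_j$ from the Stone–Weierstrass theorem.

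Put $g_j=w_jz_j$. Its derivative is
$$dg_j=w_jP_{N_{j-1}}^*dz_j+w_j(P_{N_j}^*-P_{N_{j-1}}^*)dz_j+z_j\,dw_j.$$
At each point of $K$, the norms of the first terms sum to at most $3\sum_jw_jh_j\le3$. The second terms have disjoint supports and norms at most $2$. The norms of the third terms sum to at most $\theta$. Since $K$ is convex, every finite sum $\sum_j\pm g_j$ is $(5+\theta)$-Lipschitz on $K$.

Thus $\mu\mapsto(\langle g_j,\mu\rangle)_j$ is a bounded operator $\mathcal F(K)\to\ell_1$. By Schur's theorem, it maps $(\mu_n)$ to a norm convergent sequence. Hence $\langle g_j,\mu_{n_j}\rangle\to0$. But (7.1) and requirements 1, 2 and 4 give
$$\langle g_j,\mu_{n_j}\rangle\ge\theta-2\cdot\frac\theta8-\frac\theta8>\frac\theta2,$$
a contradiction. ∎

### Part (b)

Let $r_n$ be the Rademacher functions, and let $w_A=\prod_{n\in A}r_n$ for finite $A\subset\mathbb N$. We use a cube measure, as in [10]. Choose $\gamma_A>0$ with $\sum_A\gamma_A<\infty$. Let the variables $t_A$ be independent and uniform on $[0,1]$, and put
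$$x(t)=\sum_A\gamma_At_Aw_A\in L_1.$$
For positive integers $k_n$ to be chosen, define
$$s_n=\sin(2\pi k_nt_{\{n\}}),\qquad s_A=\prod_{n\in A}s_n,\qquad\langle f,\mu_A\rangle=\mathbb E\big[s_A\,\partial_{w_A}f(x(t))\big].$$
By the theorems of Rademacher and Fubini, the directional derivatives of a Lipschitz function $f$ along $\operatorname{span}(w_A)$ exist almost surely and are linear in the direction. Integration by parts in $t_A$ shows that $\mu_A\in\mathcal F(L_1)$.

If $|A|\ge2$, then $s_A$ does not depend on $t_A$, so
$$\mu_A=\gamma_A^{-1}\,\mathbb E\Big[s_A\big(\delta(x|_{t_A=1})-\delta(x|_{t_A=0})\big)\Big].$$
By the Riemann–Lebesgue lemma for Bochner integrals, this tends to zero in norm as $k_{\max A}\to\infty$ with the earlier $k_n$ fixed. We can therefore choose the $k_n$ successively so that $\sum_{|A|\ge2}\|\mu_A\|\le1$.

For any signs $\epsilon_n$ and every $t$, the Riesz product $\prod_{n\le N}(1+\epsilon_ns_nr_n)$ has norm one in $L_1$. Differentiating $f$ in this direction and expanding the product gives
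$$\Big\|\sum_{A\subset\{1,\dots,N\}}\Big(\prod_{n\in A}\epsilon_n\Big)\mu_A\Big\|\le1.$$
Since $\|\mu_\varnothing\|\le1$, it follows that $\|\sum_{n\le N}\epsilon_n\mu_{\{n\}}\|\le3$.

On the other hand, the 1-Lipschitz function
$$f_n(x)=-\frac{\gamma_{\{n\}}}{2\pi k_n}\cos\Big(\frac{2\pi k_n}{\gamma_{\{n\}}}\int_0^1xr_n\Big)$$
satisfies $\langle f_n,\mu_{\{n\}}\rangle=\mathbb Es_n^2=\frac12$. So the series $\sum_n\mu_{\{n\}}$ is weakly unconditionally Cauchy but does not converge. By the Bessaga–Pełczyński theorem, $\mathcal F(L_1)$ contains $c_0$. ∎

## 8. A remark on sequential normality

A functional on $\mathrm{Lip}_0(M)$ is *sequentially normal* if it preserves the limits of norm-bounded, monotone, pointwise convergent sequences. Raad [20] found such a functional outside $\mathcal F(M)$ assuming a real-valued measurable cardinal, and asked whether one exists in ZFC.

The answer is yes. Adapting a construction of Pelant, Pachl [18, Theorem 8] proved that the separable modification of the uniform space $M=C[0,\omega_1]$ is incomplete, and drew the analogous consequence for uniform measures. In other words, $M$ carries a nonconvergent filter $\mathcal G$ whose image under every uniformly continuous map into a separable metric space is Cauchy.

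Put $\phi(f)=\lim_{\mathcal G}f$ for Lipschitz $f$. This is a bounded functional on $\mathrm{Lip}_0(M)$. If $(f_n)$ is norm-bounded and pointwise null, then $x\mapsto(f_n(x))_n$ is a Lipschitz map into $c_0$. It converges along $\mathcal G$, so $\phi(f_n)\to0$. Thus $\phi$ is sequentially normal.

Since $\mathcal G$ is not Cauchy in $M$, we have $r=\inf_x\phi(d(\cdot,x))>0$. For every finite set $F\ni0$,
$$\phi(d(\cdot,F))=\min_{x\in F}\phi(d(\cdot,x))\ge r.$$
But the bounded net $d(\cdot,F)$ decreases pointwise to zero. Hence $\phi\notin\mathcal F(M)$.

**Credit for methods.** Besides the sources cited in the text, the iterated limits in Section 3 are modelled on Kalton's concentration arguments [12].
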